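\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathcal{E}nd}
\newcommand{\Supp}{\mathrm{Supp}\,}

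\begin{document}

\title{Moishezon manifolds homeomorphic to $\PP^{n}$ and splitting types of jet bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the work of Hirzebruch, Kodaira, and Yau, a compact K\"ahler manifold homeomorphic to $\PP^{n}$ is biholomorphic to $\PP^{n}$. We prove the same statement for Moishezon manifolds of every dimension, as conjectured by Nakamura. The main tool is a version of bend-and-break which controls the splitting type of a vector bundle, instead of the degree of an ample divisor. As an application, we show that $\PP^{n}$ has only one complex structure of Fujiki class $\mathcal{C}$.
\end{abstract}

\maketitle


\section{Introduction}

Among compact K\"ahler manifolds, the complex projective space can be recognized from its topology alone. Hirzebruch and Kodaira proved that a compact K\"ahler manifold diffeomorphic to $\PP^{n}$ is biholomorphic to it, unless $n$ is even and the canonical bundle is ample (\cite{HK57}). Yau excluded the latter possibility (\cite{Yau77}), and by Novikov's theorem on Pontryagin classes, a homeomorphism is enough (\cite{Nov65}).

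However, birational operations do not preserve the K\"ahler condition. Flops and blow-downs of projective manifolds lead to \emph{Moishezon manifolds}, that is, compact complex manifolds bimeromorphic to projective ones. They are the same as smooth proper algebraic spaces over $\CC$ (\cite{Art70}). Such a manifold may be non-projective even when its Picard group is $\ZZ$ (Example \ref{ex:flop}).

Our goal is to show that these operations never produce a new complex structure on $\PP^{n}$.

\subsection{Uniqueness theorem for Moishezon manifolds}

The following question has been studied since the 1980s.

\begin{question}\label{que:main}
Let $X$ be a Moishezon manifold homeomorphic to $\PP^{n}$. Is $X$ biholomorphic to $\PP^{n}$?
\end{question}

The affirmative answer is Conjecture $MP_{n}$ of Nakamura (\cite{Nak92}). For $n \le 2$ it follows from the K\"ahler case, since $X$ is then projective. For $n = 3$ it was proved by Koll\'ar (\cite[Section 5.3]{Kol91}), after work of Peternell and Nakamura (\cite{Pet85, Nak87}). In higher dimensions, Nakamura obtained it under additional assumptions on the linear system of a generator of $\Pic(X)$ (\cite{Nak92}), and Siu treated the case where $X$ is a limit of projective spaces in a smooth family (\cite{Siu89}). We answer Question \ref{que:main} in all dimensions.

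\begin{theorem}\label{thm:main}
For every $n$, a Moishezon manifold homeomorphic to $\PP^{n}$ is biholomorphic to $\PP^{n}$.
\end{theorem}

The Riemann--Roch computation of \cite{HK57} is still valid for such a manifold $X$. It shows that $\Pic(X)$ is generated by a big line bundle $L$, that $K_{X} \cong L^{\pm(n+1)}$, and that
\begin{equation}\label{eqn:MY}
	2(n+1)c_{2}(X) = n\,c_{1}(X)^{2} \quad \mbox{in } \rH^{4}(X, \QQ).
\end{equation}
The difficulty is that $L$ is not known to be nef. Thus we cannot use the Kodaira vanishing theorem, the Kobayashi--Ochiai theorem (\cite{KO73}), or K\"ahler--Einstein metrics on $X$. We treat the two signs separately.

\subsection{The rationally connected case and splitting types}

The main case is that of the negative sign.

\begin{theorem}\label{thm:RCintro}
Let $X$ be a rationally connected Moishezon manifold of dimension $n \ge 2$ which satisfies \eqref{eqn:MY}. If $K_{X} \cong L^{-(n+1)}$ for a big line bundle $L$, then $X \cong \PP^{n}$.
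\end{theorem}

One would like to find lines on $X$ by Mori's bend-and-break (\cite{Mor79}). But a broken curve may have components of negative $L$-degree, so breaking need not lower the degree of the other components. We keep track of a different invariant. Let $E$ be the dual of the bundle of $1$-jets of $L$. Up to a twist, this is the canonical extension of the tangent bundle, which was studied on Fano varieties in \cite{Tia92} and used for uniformization under a semistability assumption in \cite{GKP22}. We have $c_{1}(E) = \ch_{2}(E) = 0$, but no semistability is available.

Suppose that $E$ splits as $\bigoplus \cO(m_{i})$ on a general very free rational curve. We show that this curve deforms with more than $\max m_{i} - \min m_{i}$ fixed points. Then a computation on the surface swept out by the deformation shows that $E$ is \emph{trivial} on every rational curve that breaks off (Proposition \ref{prop:breaking}). The surface is the one used by Miyaoka and Mori in \cite{MM86}. They intersect its sections with a nef divisor. We intersect them with the graded pieces of a filtration of $E$, and we use the integrality of the resulting numbers.

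\subsection{The general type case and Higgs bundles}

The positive sign is excluded by the next result.

\begin{theorem}\label{thm:generaltypeintro}
Let $X$ be a Moishezon manifold of dimension $n \ge 2$ which satisfies \eqref{eqn:MY}. If $K_{X}$ is big, then $X$ is not simply connected.
\end{theorem}

Here we follow Simpson's approach to uniformization (\cite{Sim88}), in the form developed for canonical models in \cite{GKPT19}. The canonical model of $X$ need not have the same Chern classes as $X$. Therefore we take only the stability from the canonical model, and apply it to a Higgs bundle pulled back from $X$.

\subsection{Further questions}

Our proof of Theorem \ref{thm:RCintro} needs \eqref{eqn:MY}, while the Kobayashi--Ochiai theorem has no assumption on $c_{2}$. We do not know whether this assumption can be dropped for Moishezon manifolds. It would also be interesting to have an analogue of Theorem \ref{thm:main} for quadrics of any dimension.

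\subsection{Structure of the paper}

Section \ref{sec:preliminaries} collects facts on Moishezon manifolds, rational curves, and jets. In Section \ref{sec:chern}, we repeat the computation of Hirzebruch and Kodaira. Section \ref{sec:ruled} contains two results on vector bundles on ruled surfaces, from which we deduce Theorem \ref{thm:RCintro} in Section \ref{sec:RC}. Theorem \ref{thm:generaltypeintro} is proved in Section \ref{sec:generaltype}. In the last section, we combine the two cases and give applications.

\subsection*{Notation}

\begin{itemize}
\item All varieties are defined over $\CC$, and all manifolds are connected.
\item Chern classes are taken in rational cohomology, unless we say otherwise.
\item Numerical equivalence of divisors is denoted by $\equiv$.
\item A vector bundle on $\PP^{1}$ has \emph{splitting type} $(m_{1}, \cdots, m_{r})$ if it is isomorphic to $\bigoplus_{i=1}^{r}\cO(m_{i})$ and $m_{1} \ge \cdots \ge m_{r}$.
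\item A \emph{ruled surface} is a morphism $S \to B$ from a smooth projective surface to a smooth projective curve whose general fiber is $\PP^{1}$. Singular fibers are allowed. The class of a fiber is denoted by $F$.
\end{itemize}


\section{Preliminaries}\label{sec:preliminaries}

\subsection{Moishezon manifolds}\label{ssec:moishezon}

Let $X$ be a Moishezon manifold. By \cite{Moi66}, there is a bimeromorphic holomorphic map $\pi : Y \to X$ from a smooth projective variety. We call it a \emph{projective model} of $X$, and we use the following notation throughout the paper. Write
\[
	K_{Y} = \pi^{*}K_{X} + G,
\]
where $G$ is the zero divisor of the Jacobian of $\pi$. Set $Y^{\circ} := Y \setminus \Supp G$ and $\Sigma := \pi(\Supp G)$. Then $\Sigma$ is an analytic subset of codimension at least two, and $\pi$ induces an isomorphism $Y^{\circ} \cong X \setminus \Sigma$.

We have $\pi_{*}\cO_{Y} = \cO_{X}$. The group $\pi_{1}(X) \cong \pi_{1}(Y^{\circ})$ surjects onto $\pi_{1}(Y)$. The pull-back to $Y$ of a holomorphic vector bundle on $X$ is algebraic by GAGA. A line bundle on $X$ is big if and only if its pull-back is big. For instance, if $A$ is a very ample effective divisor on $Y$, then $\cO_{X}(\pi_{*}A)$ is big. Finally, the Hodge decomposition and the Hodge symmetry hold on $X$, and more generally on any compact complex manifold bimeromorphic to a K\"ahler manifold (\cite[Theorem 5.22]{DGMS75}).

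\begin{example}\label{ex:flop}
Take a line with normal bundle $\cO(-1)^{\oplus 2}$ on a smooth quintic threefold. Blow it up, and contract the exceptional divisor $\PP^{1} \times \PP^{1}$ along the other ruling. The result is a Moishezon manifold with Picard group $\ZZ$. The big generator has degree $-1$ on the new curve, so the manifold is not projective. See \cite{Kol91} for more examples.
\end{example}

\subsection{Rational curves}

We refer to \cite{Kol96} for rational curves on projective varieties.

\begin{definition}
A non-constant holomorphic map $f : \PP^{1} \to X$ is \emph{free} (resp. \emph{very free}) if $f^{*}T_{X}$ is globally generated (resp. ample). A Moishezon manifold is \emph{rationally connected} if its projective models are.
\end{definition}

The next lemma lets us pass between $X$ and $Y$. Its second part is the analytic version of \cite[Proposition II.3.7]{Kol96}.

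\begin{lemma}\label{lem:moving}
Let $\pi : Y \to X$ be a projective model.
\begin{enumerate}
\item If $g : \PP^{1} \to Y$ is free (resp. very free) and its image meets $Y^{\circ}$, then $\pi \circ g$ is free (resp. very free).
\item Let $f : \PP^{1} \to X$ be free, and let $\Xi \subset X$ be a countable union of proper analytic subsets. Then there are arbitrarily small deformations $f'$ of $f$ such that $f'(\PP^{1}) \cap \Sigma = \emptyset$ and $f'(0) \notin \Xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $g^{*}T_{Y} \to (\pi \circ g)^{*}T_{X}$ is an isomorphism at a general point. So each line bundle summand of the target receives a nonzero map from $g^{*}T_{Y}$. This gives (1).

The graph of $f$ has normal bundle $f^{*}T_{X}$, and $\rH^{1}(f^{*}T_{X}) = 0$. By Kodaira's theorem (\cite{Kod62}), $f$ belongs to a family of maps parametrized by a ball $U$ whose tangent space at $f$ is $\rH^{0}(f^{*}T_{X})$. Since $f$ is free, after shrinking $U$ the evaluation map $\PP^{1} \times U \to X$ and its restriction to $\{0\} \times U$ are submersions. The inverse image of $\Sigma$ has codimension at least two, so it projects to a proper analytic subset of $U$. The maps sending $0$ into $\Xi$ form a countable union of proper analytic subsets of $U$. The complement of all these subsets is dense, which proves (2).
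\end{proof}

A map $f'$ as in (2) lifts to a morphism $\PP^{1} \to Y^{\circ}$. By semicontinuity, if the pull-back of a vector bundle by $f$ is globally generated, ample, or trivial, then so is its pull-back by $f'$.

\begin{lemma}\label{lem:RC}
Let $X$ be a Moishezon manifold such that $\Pic(X)$ is generated by a big line bundle $L$. If $K_{X} \cong L^{-k}$ with $k \ge 2$, then $X$ is rationally connected.
\end{lemma}

\begin{proof}
Suppose that $K_{Y}$ is pseudo-effective. Then $K_{Y} \otimes \pi^{*}L$ is big, so some positive power of it has a nonzero section. Restricting to $Y^{\circ}$ and extending across $\Sigma$, we obtain a nonzero section of a negative power of $L$. This is impossible because $L$ is big. Thus $K_{Y}$ is not pseudo-effective, and $Y$ is uniruled by \cite[Corollary 0.3]{BDPP13}. By Lemma \ref{lem:moving} (1), there is a free map $f : \PP^{1} \to X$.

Consider the maximal rationally connected fibration of $Y$ (\cite[Section IV.5]{Kol96}). It is a proper surjective morphism $\rho : Y' \to Z$ with rationally connected fibers, from a dense open subset $Y' \subset Y$ to a quasi-projective variety. Every rational curve in $Y$ which meets a very general fiber is contained in that fiber. By Lemma \ref{lem:moving} (2), we may assume that $f$ lifts to a curve $C \subset Y^{\circ}$ which lies in a fiber $\rho^{-1}(z)$.

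Assume that $\dim Z > 0$. By pulling back hypersurface sections of $Z$ which avoid $z$, we obtain infinitely many prime divisors on $Y$ disjoint from $C$. Choose one of them, $D$, which is not a component of $G$. Then $\pi(D)$ is a prime divisor on $X$ disjoint from $f(\PP^{1})$. Its line bundle is a nonzero power of $L$, so $\deg f^{*}L = 0$. On the other hand, $k \deg f^{*}L = \deg f^{*}T_{X} \ge 2$ because $f$ is free. Therefore $Z$ is a point.
\end{proof}

\subsection{The jet bundle}

Let $L$ be a line bundle on a complex manifold $X$ of dimension $n$. The bundle $J^{1}(L)$ of $1$-jets of sections of $L$ is an extension of $L$ by $\Omega_{X} \otimes L$. Splittings of this extension are the same as holomorphic connections on $L$ (\cite{Ati57}). Let $E := J^{1}(L)^{\vee}$. It has rank $n+1$, and there is an exact sequence
\begin{equation}\label{eqn:euler}
	0 \to \cO_{X} \to E \otimes L \to T_{X} \to 0.
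\end{equation}
For $(\PP^{n}, \cO(1))$, the bundle $E$ is trivial and \eqref{eqn:euler} is the Euler sequence.

\begin{lemma}\label{lem:nonsplit}
If $f : \PP^{1} \to X$ is a holomorphic map with $\deg f^{*}L \ne 0$, then the pull-back of \eqref{eqn:euler} by $f$ does not split.
\end{lemma}

\begin{proof}
There is a natural map $f^{*}J^{1}(L) \to J^{1}(f^{*}L)$ which commutes with the projections to $f^{*}L$. Thus a splitting would give a holomorphic connection on $f^{*}L$. A line bundle on $\PP^{1}$ with such a connection has degree zero.
\end{proof}

\begin{lemma}\label{lem:chernE}
Suppose that $K_{X} \cong L^{-(n+1)}$ and that \eqref{eqn:MY} holds. Then $c_{1}(E) = 0$ and $\ch_{2}(E) = 0$.
\end{lemma}

\begin{proof}
Let $h := c_{1}(L)$. Then $c_{1}(X) = (n+1)h$ and $2c_{2}(X) = n(n+1)h^{2}$, so $\ch_{2}(T_{X}) = (n+1)h^{2}/2$. By \eqref{eqn:euler}, $\ch(E)e^{h} = 1 + \ch(T_{X})$, and the right hand side agrees with $(n+1)e^{h}$ in $\rH^{\le 4}(X, \QQ)$.
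\end{proof}


\section{Chern classes}\label{sec:chern}

The argument in this section is that of \cite{HK57}. We include it to make clear that no ample class is needed.

\begin{proposition}\label{prop:HK}
Let $X$ be a Moishezon manifold homeomorphic to $\PP^{n}$, where $n \ge 2$. Then:
\begin{enumerate}
\item $\Pic(X) \cong \ZZ$ is generated by a big line bundle $L$;
\item $K_{X}$ is isomorphic to $L^{-(n+1)}$ or to $L^{n+1}$;
\item $X$ satisfies \eqref{eqn:MY}.
\end{enumerate}
\end{proposition}

\begin{proof}
Every Betti number of $X$ is at most one. By the Hodge decomposition and the Hodge symmetry, $\rH^{q}(X, \cO_{X}) = 0$ for all $q > 0$. Hence $\chi(\cO_{X}) = 1$ and $\Pic(X) \cong \rH^{2}(X, \ZZ) \cong \ZZ$. Since $X$ has a big line bundle, one of the two generators is big. Call it $L$, and let $h \in \rH^{2}(X, \ZZ)$ be its class.

A homeomorphism with $\PP^{n}$ identifies $h$ with the hyperplane class, up to sign. Thus $\int_{X}h^{n} = \pm 1$ and $w_{2}(X) = (n+1)h \bmod 2$. The total rational Pontryagin class is a topological invariant (\cite{Nov65}), so $p(X) = (1+h^{2})^{n+1}$. Because $c_{1}(X)$ reduces to $w_{2}(X)$, we can write $c_{1}(X) = (n+1+2s)h$ with $s \in \ZZ$. The Todd class is
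\[
	e^{c_{1}(X)/2}\hat{A}(X)
	= e^{c_{1}(X)/2}\left(\frac{h/2}{\sinh (h/2)}\right)^{n+1}
	= e^{sh}\left(\frac{h}{1-e^{-h}}\right)^{n+1}.
\]
The coefficient of $h^{n}$ in the last expression is $\chi(\PP^{n}, \cO(s))$. By the Riemann--Roch theorem, which holds on any compact complex manifold,
\[
	1 = \chi(\cO_{X}) = \pm\frac{(s+1)(s+2)\cdots(s+n)}{n!}.
\]
This forces $s = 0$ or $s = -n-1$, and (2) follows. In both cases,
\[
	2c_{2}(X) = c_{1}(X)^{2} - p_{1}(X) = (n+1)^{2}h^{2} - (n+1)h^{2} = n(n+1)h^{2},
\]
which gives (3).
\end{proof}


\section{Vector bundles on ruled surfaces}\label{sec:ruled}

In this section, $S \to B$ is a ruled surface and $V$ is a vector bundle of rank $r$ on $S$ such that
\[
	c_{1}(V) \equiv 0, \qquad \ch_{2}(V) = 0.
\]
We denote by $(m_{1}, \cdots, m_{r})$ the splitting type of $V$ on a general fiber.

\begin{lemma}\label{lem:flag}
There is a filtration $0 = V_{0} \subset V_{1} \subset \cdots \subset V_{r} = V$ by locally free subsheaves with the following properties:
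\begin{enumerate}
\item Each $V_{i}$ is a subbundle of $V$ outside of a finite set;
\item $V_{i}/V_{i-1} \cong \cI_{Z_{i}}(M_{i})$, where $Z_{i}$ is a finite subscheme and $M_{i}$ is a divisor with $M_{i} \cdot F = m_{i}$;
\item $\sum_{i}M_{i} \equiv 0$ and $\sum_{i}M_{i}^{2} = 2\sum_{i}\mathrm{length}(Z_{i})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The generic fiber is the projective line over $\CC(B)$, and on it $V$ is isomorphic to $\bigoplus_{i}\cO(m_{i})$. Let $V_{i} \subset V$ be the saturated subsheaf which extends the sum of the first $i$ summands. It is reflexive, hence locally free. The quotient $V/V_{i}$ is torsion-free, hence locally free outside of a finite set. The sheaf $V_{i}/V_{i-1}$ is torsion-free of rank one, so it has the form in (2). Finally, $\ch_{2}(\cI_{Z_{i}}(M_{i})) = M_{i}^{2}/2 - \mathrm{length}(Z_{i})$, and (3) follows from the additivity of the Chern character.
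\end{proof}

The first consequence is a special case of the classical principle that the second Chern class counts jumping lines (see, for instance, \cite{Bar77}).

\begin{lemma}\label{lem:nojumping}
If $V$ is trivial on a general fiber, then it is trivial on every irreducible component of every fiber.
\end{lemma}

\begin{proof}
We have $M_{i} \cdot F = 0$ and $F^{2} = 0$. By the Hodge index theorem, $M_{i}^{2} \le 0$, with equality only if $M_{i}$ is numerically a multiple of $F$. By Lemma \ref{lem:flag} (3), equality holds for all $i$, and every $Z_{i}$ is empty. A component of a fiber is a smooth rational curve, and on it $V$ is a successive extension of trivial line bundles. Since $\rH^{1}(\PP^{1}, \cO) = 0$, it is trivial.
\end{proof}

The following proposition is the key step of this paper. It says that a similar conclusion holds for any splitting type, provided that $V$ is trivial along sufficiently many sections.

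\begin{proposition}\label{prop:breaking}
Suppose that the ruled surface $S \to B$ is obtained from $\PP^{1} \times B$ by a sequence of point blow-ups $\mu : S \to \PP^{1} \times B$. Let $p_{1}, \cdots, p_{N} \in \PP^{1}$ be distinct points, and let $\sigma_{j} \subset S$ be the strict transform of $\{p_{j}\} \times B$. Assume that:
\begin{enumerate}
\item $V|_{\sigma_{j}}$ is trivial for $1 \le j \le N$;
\item $m_{1} - m_{r} < N$.
\end{enumerate}
Then $V$ is trivial on every irreducible $\mu$-exceptional curve.
\end{proposition}

\begin{proof}
Let $\sigma$ be the pull-back of the class of $\{p\} \times B$, and let $e_{\nu}$ be the total transform on $S$ of the exceptional curve of the $\nu$-th blow-up. The classes $\sigma$, $F$, and $e_{\nu}$ form a basis of the group of divisors modulo numerical equivalence. We have $\sigma \cdot F = 1$ and $e_{\nu}^{2} = -1$, and all other products of two basis elements are zero. For the divisors $M_{i}$ in Lemma \ref{lem:flag}, write
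\[
	M_{i} \equiv m_{i}\sigma + b_{i}F - \sum_{\nu}c_{i\nu}e_{\nu},
	\qquad b_{i}, c_{i\nu} \in \ZZ.
\]
Set $Q := \sum_{i, \nu}c_{i\nu}^{2}$ and $w := m_{1} - m_{r}$. By Lemma \ref{lem:flag} (3), we have $\sum_{i}c_{i\nu} = 0$ for every $\nu$, and
\begin{equation}\label{eqn:length}
	2\sum_{i}\mathrm{length}(Z_{i}) = 2\sum_{i}m_{i}b_{i} - Q.
\end{equation}

\textsf{Step 1.} Each section gives an upper bound for $\sum_{i}m_{i}b_{i}$.

Let $I_{j}$ be the set of indices $\nu$ such that the $\nu$-th center lies on the strict transform of $\{p_{j}\} \times B$. The sets $I_{1}, \cdots, I_{N}$ are pairwise disjoint. Since $\{p_{j}\} \times B$ is smooth, $\sigma_{j} \equiv \sigma - \sum_{\nu \in I_{j}}e_{\nu}$. Hence
\[
	M_{i} \cdot \sigma_{j} = b_{i} - \sum_{\nu \in I_{j}}c_{i\nu}.
\]
By Lemma \ref{lem:flag} (1), $V_{i}|_{\sigma_{j}}$ is a subsheaf of the trivial bundle $V|_{\sigma_{j}}$. Therefore $(M_{1} + \cdots + M_{i}) \cdot \sigma_{j} \le 0$, with equality for $i = r$. Summation by parts gives
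\[
	\sum_{i=1}^{r}m_{i}(M_{i} \cdot \sigma_{j})
	= \sum_{i=1}^{r-1}(m_{i} - m_{i+1})(M_{1} + \cdots + M_{i}) \cdot \sigma_{j} \le 0.
\]
In other words, for every $j$,
\begin{equation}\label{eqn:section}
	\sum_{i}m_{i}b_{i} \le \sum_{\nu \in I_{j}}\sum_{i}m_{i}c_{i\nu}.
\end{equation}

\textsf{Step 2.} We have $2N\sum_{i}m_{i}b_{i} \le wQ$.

Let $\overline{m} := (m_{1} + m_{r})/2$, so that $|m_{i} - \overline{m}| \le w/2$ for all $i$. Fix $\nu$. Because the numbers $c_{i\nu}$ are integers with sum zero,
\begin{equation}\label{eqn:integrality}
	\sum_{i}m_{i}c_{i\nu} = \sum_{i}(m_{i} - \overline{m})c_{i\nu}
	\le \frac{w}{2}\sum_{i}|c_{i\nu}| \le \frac{w}{2}\sum_{i}c_{i\nu}^{2}.
\end{equation}
Add the $N$ inequalities \eqref{eqn:section} and apply \eqref{eqn:integrality}. Each $\nu$ belongs to at most one $I_{j}$, so the claim follows.

\textsf{Step 3.} $V$ is trivial on the exceptional curves.

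From \eqref{eqn:length} and Step 2,
\[
	0 \le 2\sum_{i}\mathrm{length}(Z_{i}) \le \left(\frac{w}{N} - 1\right)Q.
\]
Since $w < N$, we conclude that $Q = 0$ and that every $Z_{i}$ is empty. Then $M_{i} \equiv m_{i}\sigma + b_{i}F$ has degree zero on each $\mu$-exceptional curve. On such a curve, $V$ is a successive extension of trivial line bundles, hence trivial.
\end{proof}

\begin{example}
The inequality in (2) has to be strict. Let $B = \PP^{1}$ and $N = 2$, and blow up one point on each of $\{p_{1}\} \times B$ and $\{p_{2}\} \times B$. For $M := \sigma + F - e_{1} - e_{2}$, we have $M^{2} = 0$ and $M \cdot \sigma_{j} = 0$. Thus $V := \cO(M) \oplus \cO(-M)$ satisfies all of the assumptions, except that $m_{1} - m_{2} = N$. Its restriction to $e_{1}$ is $\cO(1) \oplus \cO(-1)$.
\end{example}


\section{The rationally connected case}\label{sec:RC}

In this section, $X$ and $L$ are as in Theorem \ref{thm:RCintro}. We fix a projective model $\pi : Y \to X$, and set $E := J^{1}(L)^{\vee}$ and $E_{Y} := \pi^{*}E$. By Lemma \ref{lem:chernE}, the results of Section \ref{sec:ruled} apply to the pull-back of $E_{Y}$ to any ruled surface mapping to $Y$.

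\subsection{A rational curve with trivial splitting type}

We first compare the splitting type of $E$ with the number of points that can be fixed.

\begin{lemma}\label{lem:width}
Let $f : \PP^{1} \to X$ be very free. Let $d := \deg f^{*}L$, let $(m_{1}, \cdots, m_{n+1})$ be the splitting type of $f^{*}E$, and set $N := m_{1} + d$. Then
\[
	m_{1} - m_{n+1} < N \quad \mbox{and} \quad \rH^{0}(\PP^{1}, f^{*}T_{X} \otimes \cO(-N)) \ne 0.
\]
\end{lemma}

\begin{proof}
We have $d > 0$, because $(n+1)d = \deg f^{*}T_{X}$. The pull-back of \eqref{eqn:euler} is
\[
	0 \to \cO \to \bigoplus_{i=1}^{n+1}\cO(m_{i} + d) \to f^{*}T_{X} \to 0.
\]
Suppose that $m_{n+1} + d \le 0$, and consider the component $\cO \to \cO(m_{n+1} + d)$ of the first map. If it is zero, then $\cO(m_{n+1} + d)$ is a quotient of the ample bundle $f^{*}T_{X}$, which is impossible. If it is nonzero, then it is an isomorphism and the sequence splits, contrary to Lemma \ref{lem:nonsplit}. Thus $m_{n+1} + d \ge 1$, which is the first assertion.

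In particular $N \ge 1$, so the summand $\cO(N)$ is not contained in the subsheaf $\cO$. Hence it maps nontrivially to $f^{*}T_{X}$.
\end{proof}

\begin{proposition}\label{prop:trivialcurve}
There is a non-constant holomorphic map $f : \PP^{1} \to X$ such that $f^{*}E$ is trivial.
\end{proposition}

\begin{proof}
\textsf{Step 1.} We bend a very free curve.

Since $Y$ is rationally connected, it has a very free rational curve through a general point. By Lemma \ref{lem:moving}, there is also a very free rational curve contained in $Y^{\circ}$. The scheme $\Hom(\PP^{1}, Y^{\circ})$ is smooth at any very free map $g$, with tangent space $\rH^{0}(g^{*}T_{Y})$ (\cite[Theorem II.1.7]{Kol96}). By semicontinuity, there is a nonempty smooth irreducible open subset $\cH \subset \Hom(\PP^{1}, Y^{\circ})$ which consists of very free maps, and on which the splitting type $(m_{1}, \cdots, m_{n+1})$ of $g^{*}E_{Y}$ is constant. Note that $g^{*}T_{Y} \cong (\pi \circ g)^{*}T_{X}$ for $g \in \cH$. Thus Lemma \ref{lem:width} applies to $\pi \circ g$, with a number $N$ which does not depend on $g$.

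Choose distinct points $p_{1}, \cdots, p_{N} \in \PP^{1}$ and consider
\[
	\mathrm{ev} : \cH \to Y^{N}, \qquad g \mapsto (g(p_{1}), \cdots, g(p_{N})).
\]
The kernel of its differential at $g$ is $\rH^{0}(g^{*}T_{Y}(-p_{1} - \cdots - p_{N}))$. By Lemma \ref{lem:width}, this is nonzero for every $g \in \cH$. By generic smoothness, the image of $\mathrm{ev}$ has smaller dimension than $\cH$. Hence there is a non-constant morphism $t \mapsto g_{t}$ from a smooth connected curve $B^{\circ}$ to a fiber of $\mathrm{ev}$. The points $y_{j} := g_{t}(p_{j}) \in Y^{\circ}$ do not depend on $t$.

Let $B$ be the smooth completion of $B^{\circ}$. Resolve the rational map $\PP^{1} \times B \dashrightarrow Y$ by a sequence of point blow-ups $\mu : S \to \PP^{1} \times B$, and let $\phi : S \to Y$ be the resulting morphism. It contracts the strict transform $\sigma_{j}$ of $\{p_{j}\} \times B$ to the point $y_{j}$. So $V := \phi^{*}E_{Y}$ is trivial on each $\sigma_{j}$. Moreover, $m_{1} - m_{n+1} < N$ by Lemma \ref{lem:width}. By Proposition \ref{prop:breaking}, $V$ is trivial on every irreducible $\mu$-exceptional curve.

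\textsf{Step 2.} Some $\mu$-exceptional curve is not contracted by $\pi \circ \phi$.

Let $A$ be an ample divisor on $Y$. For a general $p \in \PP^{1}$, the map $t \mapsto g_{t}(p)$ is not constant. Hence $\phi^{*}A$ has positive degree on $\mu^{*}(\{p\} \times B)$, and therefore on $\mu^{*}(\{p_{1}\} \times B)$. But it has degree zero on $\sigma_{1}$. So there is a point $z \in \{p_{1}\} \times B$ such that $\phi(\mu^{-1}(z))$ is a curve. This curve is connected, and it contains $y_{1}$ because $\mu^{-1}(z)$ meets $\sigma_{1}$. Thus some component $R \cong \PP^{1}$ of $\mu^{-1}(z)$ maps onto a curve through $y_{1}$. Since $y_{1} \in Y^{\circ}$, the map $f := \pi \circ \phi|_{R}$ is not constant. By Step 1, $f^{*}E$ is trivial.
\end{proof}

\subsection{Triviality of the jet bundle}

Next we spread the triviality from one curve to all of $X$. The use of the family of rational curves through a fixed point is standard in the study of uniform bundles (see \cite{AW01, BdS09}). In our situation the family may have reducible members, and Lemma \ref{lem:nojumping} takes care of them.

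\begin{proposition}\label{prop:Etrivial}
The bundle $E$ is trivial.
\end{proposition}

\begin{proof}
\textsf{Step 1.} We construct a complete family of curves through one point which covers $Y$.

Let $f$ be the map in Proposition \ref{prop:trivialcurve}, and let $d := \deg f^{*}L$. By \eqref{eqn:euler}, $\cO$ is a subsheaf of $\cO(d)^{\oplus (n+1)}$ with quotient $f^{*}T_{X}$. So $d \ge 0$. If $d = 0$, then $f^{*}T_{X}$ is trivial, which is impossible because $df : \cO(2) \to f^{*}T_{X}$ is nonzero. Thus $d > 0$ and $f$ is very free. By Lemma \ref{lem:moving} (2), there is a very free map $g : \PP^{1} \to Y^{\circ}$ such that $g^{*}E_{Y}$ is trivial. Let $y := g(0)$.

The scheme $\Hom(\PP^{1}, Y; 0 \mapsto y)$ is smooth at $g$. Let $\cH_{y}$ be an irreducible open neighborhood of $g$ in it, such that $E_{Y}$ is trivial on every member. Since $g$ is very free, the evaluation map $\PP^{1} \times \cH_{y} \to Y$ is dominant (\cite[Section II.3]{Kol96}).

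We regard the members of $\cH_{y}$ as genus zero stable maps with the marked point $0$. The moduli stack of such stable maps of class $g_{*}[\PP^{1}]$ is a proper Deligne--Mumford stack with a projective coarse moduli space (\cite{BM96, FP97}). It admits a finite surjective morphism from a scheme (\cite[Proposition 2.6]{Vis89}). Therefore some irreducible projective variety $T$ maps onto the closure of the image of $\cH_{y}$. We obtain a family $\rho : U \to T$ of connected nodal curves of genus zero, a section $\tau : T \to U$, and a morphism $\phi : U \to Y$ such that:
\begin{enumerate}
\item $\phi \circ \tau$ is the constant map to $y$;
\item A general fiber of $\rho$ is $\PP^{1}$, and $\phi^{*}E_{Y}$ is trivial on it;
\item $\phi$ is surjective, as its image is closed and dense.
\end{enumerate}

\textsf{Step 2.} The bundle $\phi^{*}E_{Y}$ is trivial.

Let $t \in T$. Choose a morphism from a smooth projective curve $B$ to $T$ whose image contains $t$ and a general point. A resolution of $U \times_{T} B$ is a ruled surface over $B$. By Lemma \ref{lem:nojumping}, $\phi^{*}E_{Y}$ is trivial on each component of $\rho^{-1}(t)$. Because $\rho^{-1}(t)$ is a nodal tree of smooth rational curves, $\phi^{*}E_{Y}$ is trivial on the whole fiber, and its first cohomology there vanishes. By cohomology and base change, $W := \rho_{*}\phi^{*}E_{Y}$ is locally free and $\rho^{*}W \cong \phi^{*}E_{Y}$. Then $W \cong \tau^{*}\phi^{*}E_{Y}$, which is trivial by (1).

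\textsf{Step 3.} The bundle $E$ is trivial.

Nefness of a vector bundle can be checked after pulling back by a surjective projective morphism. So both $E_{Y}$ and $E_{Y}^{\vee}$ are nef. By \cite[Theorem 1.18]{DPS94}, such a bundle has a filtration by subbundles whose quotients come from unitary representations of $\pi_{1}(Y)$. Since $Y$ is rationally connected, it is simply connected and $\rH^{1}(Y, \cO_{Y}) = 0$ (\cite[Corollary 4.18]{Deb01}). Hence the quotients are trivial and the filtration splits. Therefore $E_{Y}$ is trivial, and so is $E \cong \pi_{*}E_{Y}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:RCintro}]
By Proposition \ref{prop:Etrivial}, $L$ is a quotient of $J^{1}(L) \cong \cO_{X}^{\oplus (n+1)}$. This defines a holomorphic map $\psi : X \to \PP^{n}$ with $\psi^{*}\cO(1) \cong L$. Since $L$ is big, $\psi$ is generically finite. Its Jacobian is then a nonzero section of $K_{X} \otimes L^{n+1} \cong \cO_{X}$, so it vanishes nowhere. Thus $\psi$ is an unramified covering of the simply connected manifold $\PP^{n}$, hence an isomorphism.
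\end{proof}


\section{The general type case}\label{sec:generaltype}

Recall that a \emph{Higgs bundle} on a smooth projective variety $Y$ of dimension $n$ is a vector bundle $V$ with an $\cO_{Y}$-linear map $\theta : V \to V \otimes \Omega_{Y}$ such that $\theta \wedge \theta = 0$. For a nef $\QQ$-divisor $H$ and a nonzero torsion-free sheaf $\cF$, let
\[
	\mu_{H}(\cF) := \frac{c_{1}(\cF) \cdot H^{n-1}}{\mathrm{rank}\, \cF}.
\]
The Higgs bundle is \emph{$H$-stable} if $\mu_{H}(\cF) < \mu_{H}(V)$ for every $\theta$-invariant subsheaf $\cF$ with $0 < \mathrm{rank}\, \cF < \mathrm{rank}\, V$. It is \emph{$H$-polystable} if it is a direct sum of $H$-stable Higgs bundles of the same slope. We need two known results.

\begin{theorem}[\protect{\cite{Sim88}, \cite[Theorem 1, Corollary 1.3]{Sim92}}]\label{thm:simpson}
Let $H$ be ample.
\begin{enumerate}
\item A Higgs bundle is $H$-polystable if and only if it has a Hermitian--Yang--Mills metric. In particular, if $(V, \theta)$ is $H$-stable, then $(\End(V), \mathrm{ad}\, \theta)$ is $H$-polystable.
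\item The category of $H$-polystable Higgs bundles with $c_{1} \cdot H^{n-1} = \ch_{2} \cdot H^{n-2} = 0$ is equivalent to that of semisimple complex representations of $\pi_{1}(Y)$. A trivial representation corresponds to a trivial bundle with the zero Higgs field.
\end{enumerate}
\end{theorem}

\begin{theorem}[\protect{\cite{Eno88}, \cite[Theorem A]{Gue16}}]\label{thm:semistable}
Let $Z$ be a projective variety with canonical singularities and ample $K_{Z}$. Then the tangent sheaf of $Z$, and hence its dual $\Omega_{Z}^{[1]}$, is slope semistable with respect to $K_{Z}$.
\end{theorem}

Let $X$ be as in Theorem \ref{thm:generaltypeintro}. A projective model $Y$ of $X$ is of general type. By \cite{BCHM10}, it has a canonical model $Z$, which has canonical singularities and ample $K_{Z}$. After blowing up $Y$, we may assume that there is a birational morphism $q : Y \to Z$. Set $P := q^{*}K_{Z}$ and $\delta := K_{Z}^{n} > 0$.

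\begin{lemma}\label{lem:degreebound}
We have $c_{1}(\pi^{*}\Omega_{X}) \cdot P^{n-1} = \delta$. If $\cF \subset \pi^{*}\Omega_{X}$ is a subsheaf of rank $k$, then $c_{1}(\cF) \cdot P^{n-1} \le k\delta/n$.
\end{lemma}

\begin{proof}
Write $K_{Y} = P + G'$, where $G'$ is effective and $q$-exceptional. Every pluricanonical form on $Y^{\circ} \cong X \setminus \Sigma$ extends to $X$. So every member of $|mK_{Y}|$ contains $mG$, where $G$ is the divisor in Section \ref{ssec:moishezon}. For a sufficiently divisible $m$, the system $|mP|$ is base point free, and it follows that $G \le G'$. In particular, $G$ is $q$-exceptional.

Let $Z^{\circ} \subset Z$ be the open set over which $q$ is an isomorphism. Its complement has codimension at least two, and $q^{-1}(Z^{\circ}) \subset Y^{\circ}$. Thus $\pi^{*}\Omega_{X}$ is identified with $\Omega_{Z}^{[1]}$ over $Z^{\circ}$. The restriction of $\cF$ extends to a subsheaf of $\Omega_{Z}^{[1]}$ whose first Chern class is $q_{*}c_{1}(\cF)$. Now both assertions follow from the projection formula and Theorem \ref{thm:semistable}.
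\end{proof}

Let $V := \pi^{*}\Omega_{X} \oplus \cO_{Y}$. Define $\theta$ to be zero on $\cO_{Y}$, and to be the natural injection
\[
	\pi^{*}\Omega_{X} \to \Omega_{Y} = \cO_{Y} \otimes \Omega_{Y} \subset V \otimes \Omega_{Y}
\]
on the first summand. Then $(V, \theta)$ is a Higgs bundle.

\begin{proposition}\label{prop:stable}
There is an ample $\QQ$-divisor $H$ on $Y$ such that $(V, \theta)$ is $H$-stable.
\end{proposition}

\begin{proof}
Let $\cF \subset V$ be a $\theta$-invariant subsheaf of rank $k$, where $1 \le k \le n$. Then $\cF \cap \cO_{Y} \ne 0$. Indeed, if $\cF \not\subset \cO_{Y}$, then $\theta(\cF)$ is a nonzero subsheaf of $(\cF \cap \cO_{Y}) \otimes \Omega_{Y}$. Hence $\cF$ is an extension of a subsheaf of $\pi^{*}\Omega_{X}$ of rank $k-1$ by a nonzero ideal sheaf. By Lemma \ref{lem:degreebound},
\begin{equation}\label{eqn:gap}
	\mu_{P}(\cF) \le \frac{(k-1)\delta}{kn} \le \frac{(n-1)\delta}{n^{2}} < \frac{\delta}{n+1} = \mu_{P}(V).
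\end{equation}

Choose an ample divisor $A$ such that $V^{\vee}(A)$ is globally generated. Then $V$, and hence $\cF$, embeds into a direct sum of copies of $\cO_{Y}(A)$. So $kA - c_{1}(\cF)$ is an effective class. Since $A$ and $P$ are nef,
\[
	c_{1}(\cF) \cdot A^{i} \cdot P^{n-1-i} \le k\, A^{i+1} \cdot P^{n-1-i}, \qquad 1 \le i \le n-1.
\]
Therefore there is a constant $C$, independent of $\cF$, such that $\mu_{P + \epsilon A}(\cF) \le \mu_{P}(\cF) + C\epsilon$ for all $0 < \epsilon \le 1$. The gap in \eqref{eqn:gap} is also independent of $\cF$, and $\mu_{P + \epsilon A}(V)$ tends to $\mu_{P}(V)$ as $\epsilon \to 0$. Thus $H := P + \epsilon A$ works for a small rational $\epsilon > 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generaltypeintro}]
By Proposition \ref{prop:stable} and Theorem \ref{thm:simpson} (1), the Higgs bundle $(\End(V), \mathrm{ad}\, \theta)$ is $H$-polystable. Its first Chern class is zero, and by \eqref{eqn:MY},
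\[
	\ch_{2}(\End(V)) = \pi^{*}\left(n\,c_{1}(X)^{2} - 2(n+1)c_{2}(X)\right) = 0.
\]
If $X$ is simply connected, then so is $Y$, and Theorem \ref{thm:simpson} (2) gives $\mathrm{ad}\, \theta = 0$. But for a nonzero tangent vector $v$ at a point of $Y^{\circ}$, the endomorphism $\theta(v)$ is nonzero and nilpotent, so it is not central. This is a contradiction.
\end{proof}


\section{Uniqueness of the complex structure}\label{sec:uniqueness}

We can now answer Question \ref{que:main}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The case $n = 1$ is classical, so let $n \ge 2$. By Proposition \ref{prop:HK}, $X$ satisfies \eqref{eqn:MY}, its Picard group is generated by a big line bundle $L$, and $K_{X} \cong L^{\pm(n+1)}$. Because $X$ is simply connected, Theorem \ref{thm:generaltypeintro} excludes the positive sign. Then $X$ is rationally connected by Lemma \ref{lem:RC}, and $X \cong \PP^{n}$ by Theorem \ref{thm:RCintro}.
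\end{proof}

A compact complex manifold is of \emph{Fujiki class $\mathcal{C}$} if it is bimeromorphic to a compact K\"ahler manifold.

\begin{corollary}
A compact complex manifold of Fujiki class $\mathcal{C}$ which is homeomorphic to $\PP^{n}$ is biholomorphic to $\PP^{n}$.
\end{corollary}

\begin{proof}
Let $X$ be such a manifold, and let $Y$ be a compact K\"ahler manifold bimeromorphic to it. From the Hodge decomposition and $b_{2}(X) = 1$, we have $h^{2,0}(X) = 0$. This number is a bimeromorphic invariant, so $Y$ is projective by the Kodaira embedding theorem. Hence $X$ is Moishezon, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} contains Siu's nondeformability theorem (\cite{Siu89}), which we did not use. Let $\{X_{t}\}$ be a smooth family of compact complex manifolds over a disc, with $X_{t} \cong \PP^{n}$ for $t \ne 0$. Then $X_{0}$ is diffeomorphic to $\PP^{n}$. By the semicontinuity of $h^{0}(X_{t}, K_{X_{t}}^{-m})$, its anticanonical bundle is big, so $X_{0}$ is Moishezon. Therefore $X_{0} \cong \PP^{n}$.
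\end{remark}


\end{document}
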